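\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}{Question}[section]

\DeclareMathOperator{\diverge}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gr}{\mathrm{Gr}}

\title[Viscosity Solutions to the Minimal Surface System]{Stationarity and optimal partial regularity for viscosity solutions to the minimal surface system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Lipschitz viscosity solution to the minimal surface system is stationary, in all dimensions and codimensions. Such solutions are therefore analytic in dimension $n\leq 3$. For $n\geq 4$ the singular set is $(n-4)$-rectifiable with locally finite measure, which is optimal. We also show that Lipschitz continuity cannot be relaxed to continuity: there are nowhere differentiable viscosity solutions whenever the dimension is at least $8$ and the codimension is at least $10$.
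\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a domain and let $u:\Omega\to\R^m$ be Lipschitz. Its graph $\G_u\subset\R^{n+m}$ carries the metric $g:=I+Du^TDu$ and has area
$$
 \mathcal{A}(\G_u)=\int_\Omega\sqrt{g}\,dx,\qquad \sqrt g:=\sqrt{\det g}.
$$
One calls $u$ \emph{stationary} if the area is critical under compactly supported deformations of the ambient space. For $u\in C^2$ this amounts to the \emph{minimal surface system}
\begin{equation}\label{MSS}
 g^{ij}u^\beta_{ij}=0,\qquad \beta=1,\ldots,m.
\end{equation}
Savin \cite{Sa} introduced a weaker notion, that of a \emph{viscosity solution}. It makes sense for continuous maps and asks only that $\G_u$ obey the barrier principle for minimal submanifolds. Equivalently, $\G_u$ is an $(n,0)$-set in the sense of White \cite{Wh}. Savin proved that a viscosity solution which is uniformly close to an affine map is smooth.

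The singular sets of both kinds of solution were studied by Dimler in \cite{Di1}. There the Hausdorff dimension of the singular set is bounded by $n-4$ for Lipschitz stationary solutions\footnote{In \cite{Di2} this bound is traced back to work of Duggan.} and by $n-\epsilon$ for Lipschitz viscosity solutions, where $\epsilon>0$ depends on the Lipschitz constant. Whether Lipschitz viscosity solutions are stationary is left open. The best results we know of are in the recent paper \cite{Di2}, which proves analyticity when $n=2$ and gives an explicit $\epsilon<1$ when $n\geq3$. Both papers point to the same obstacle, namely that no monotonicity formula is available for viscosity solutions.

In this paper we settle the question. We show that \emph{every Lipschitz viscosity solution is stationary}, for all $n$ and $m$ (Theorem \ref{main}). Thus the bound $n-4$ holds without assuming stationarity, and there are no singularities when $n\leq3$. Combining this with the work of Naber and Valtorta \cite{NV}, we find that the singular set is $(n-4)$-rectifiable with locally finite $\Hs^{n-4}$-measure and that $D^2u$ is locally in weak $L^4$ (Theorem \ref{partreg}). We then ask whether stationarity holds in the whole class considered by Savin, and find that it does not. For $n\geq8$ and $m\geq10$ we construct \emph{continuous viscosity solutions which are nowhere differentiable} (Theorem \ref{wild}). Their singular set is the entire domain.

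To prove stationarity, we do not look for a monotonicity formula for the area. Instead, we use duality to place on $\G_u$ an auxiliary varifold whose first variation vanishes on \emph{gradient} vector fields. Radial fields are gradients, so this varifold does satisfy the monotonicity formula, and the singular points at which its density is positive form a set of dimension at most $n-3$. This set is small enough that the density solves a uniformly elliptic equation in divergence form across the \emph{whole} singular set. By the Harnack inequality the density is then positive everywhere, so there are no other singular points.

Several of these ingredients have a history. The duality argument is modeled on the construction of Green currents by Duval and Sibony \cite{DS} and by Harvey and Lawson \cite{HL}. The density plays the role of an adjoint solution for a non-divergence operator, as in \cite{FS}. In complex geometry, Lelong numbers and analyticity theorems for positive plurisubharmonic currents are analogous to what we do here; see \cite{Sk} and \cite{Dn}. The stratification argument is Almgren's, in the form given in \cite{Si2}. Our counterexample is inspired by the dimension-raising open maps of Keldysh \cite{Ke} and Walsh \cite{Wa}, although we do not use their results.

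Finally, we recall why the number four is optimal. Lawson and Osserman \cite{LO} showed that the map $\R^4=\mathbb{C}^2\to\R^3$ given by
\begin{equation}\label{LOcone}
 u(z_1,z_2)=\frac{\sqrt5}{2}\,\frac{(|z_1|^2-|z_2|^2,\ 2z_1\overline{z_2})}{\sqrt{|z_1|^2+|z_2|^2}}
\end{equation}
is a Lipschitz stationary solution which is singular at the origin. They also conjectured that a Lipschitz map which is critical for the area under variations $u+t\varphi$ alone is stationary. Hirsch, Mooney and Tione \cite{HMT} proved this for $n=2$. We do not resolve that conjecture for $n\geq 3$, but Theorem \ref{main} reduces it to verifying the barrier principle.

\section{Preliminaries}

We write points of $\R^{n+m}$ as $Y=(x,z)$ and set $\pi(Y):=x$. The Grassmannian of $n$-dimensional subspaces of $\R^{n+m}$ is denoted by $\Gr$. For a subspace $T$ and a $C^2$ function $G$, we let $\Delta_TG$ be the trace of $D^2G$ on $T$. We use $\pi$ to identify sets and functions on $\G_u$ with sets and functions on $\Omega$.

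\subsection{Notions of Solution}
A Lipschitz map $u$ is stationary if
$$
 \int_{\G_u}\diverge_{\G_u}X\,d\Hs^n=0\quad\text{for all }X\in C^1_c(\Omega\times\R^m;\R^{n+m}).
$$

\begin{defn}[Viscosity Solution]\label{viscdef}
A continuous map $u:\Omega\to\R^m$ is a viscosity solution to the minimal surface system if, whenever $G$ is $C^2$ and $G|_{\G_u}$ has a local maximum at $Y$, there is a $T\in\Gr$ with $T\perp\nabla G(Y)$ and $\Delta_TG(Y)\leq0$.
\end{defn}

This is the definition in \cite{Sa}: since $\Gr$ is compact, no such $T$ exists exactly when $G$ is a comparison function near $Y$ in the terminology of that paper. It is observed there that stationary solutions are viscosity solutions, that $C^2$ viscosity solutions solve \eqref{MSS}, and that locally uniform limits of viscosity solutions are viscosity solutions.

\begin{rmk}\label{dummy}
If $u$ is a viscosity solution, then so are $x\mapsto(u(x),0)$ and $(x,t)\mapsto u(x)$. For the second map, note that $G_t=0$ and $G_{tt}\leq0$ at a local maximum. We may therefore add the $t$-direction to the plane obtained by freezing $t$.
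\end{rmk}

\subsection{Known Regularity Results}
The \emph{singular set} $\Sigma$ of $u$ is the relatively closed set of points near which $u$ is not $C^2$. A viscosity solution is real analytic in $\Omega\setminus\Sigma$.

\begin{thm}[{\cite[Theorem 1.5]{Sa}}]\label{Savin}
Let $u:B_1^n(0)\to\R^m$ be a viscosity solution and let $\ell$ be affine. There are $\epsilon_0,C>0$, depending only on $n$, $m$ and $|D\ell|$, such that if $|u-\ell|\leq\epsilon\leq\epsilon_0$, then $u\in C^2(B^n_{1/2}(0))$ and $|D^2u|\leq C\epsilon$ there.
\end{thm}

In particular, points of differentiability are regular. By Rademacher's Theorem, $\Hs^n(\Sigma)=0$ for every Lipschitz viscosity solution.

\begin{thm}[{\cite{Fi}, \cite[Theorem 3.7]{Di1}}]\label{known}
A Lipschitz stationary solution is smooth if $n\leq3$. If $n\geq4$, its singular set has Hausdorff dimension at most $n-4$.
\end{thm}

\section{Adjoint Varifolds}

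Throughout this section, $n\geq3$ and $u:\Omega\to\R^m$ is a Lipschitz viscosity solution with singular set $\Sigma$. A \emph{varifold} in an open set $U\subset\R^{n+m}$ is a Radon measure $V$ on $U\times\Gr$. Its projection to $U$ is denoted by $\mu_V$. No rectifiability is assumed.

\begin{defn}[Adjoint Varifold]
Let $D\subset\Omega$ be open. A varifold $V$ in $D\times\R^m$ is an adjoint varifold for $u$ over $D$ if $\supp\mu_V\subset\G_u$ and
\begin{equation}\label{adjoint}
 \int\Delta_TG(Y)\,dV(Y,T)=0\quad\text{for all }G\in C_c^2(D\times\R^m).
\end{equation}
\end{defn}

\subsection{Existence and Monotonicity}

\begin{lem}[Existence]\label{exist}
If $B=B_r^n(x_0)\subset\subset\Omega$, then $u$ has a non-zero adjoint varifold over $B\setminus\{x_0\}$.
\end{lem}
\begin{proof}
Let $K$ and $K'$ be the graphs of $u$ over $\overline B$ and $\partial B$, and set $Y_0:=(x_0,u(x_0))$. Let $E$ be the disjoint union of the compact spaces $K\times\Gr$ and $K'$. For $G\in C^2(\R^{n+m})$, define $\widehat G\in C(E)$ to be $-\Delta_TG(Y)$ on $K\times\Gr$ and $G$ on $K'$.

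Suppose $\widehat G\geq0$ and let $\epsilon>0$. Then $\Delta_T(\epsilon|Y|^2-G)>0$ on $K\times\Gr$. By Definition \ref{viscdef}, the maximum of $\epsilon|Y|^2-G$ over $K$ is attained on $K'$. Letting $\epsilon\to0$ gives $G\geq0$ on $K$. Hence $\widehat G\mapsto G(Y_0)$ is a well-defined positive linear functional on a subspace of $C(E)$. This subspace contains a strictly positive function, as we see by taking $G=C-|Y|^2$. By the Hahn--Banach Theorem, the functional extends to a positive functional on $C(E)$. Thus there are finite positive measures $V$ on $K\times\Gr$ and $\omega$ on $K'$ such that
$$
 G(Y_0)=\int_{K'}G\,d\omega-\int\Delta_TG\,dV\quad\text{for all }G\in C^2(\R^{n+m}).
$$
The part of $V$ lying over $B\setminus\{x_0\}$ satisfies \eqref{adjoint}. It is not zero, since $\int\Delta_TG\,dV=-1$ for any $G\in C_c^2(B\times\R^m)$ which equals $1$ near $Y_0$.
\end{proof}

\begin{lem}[Monotonicity Formula]\label{mono}
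Let $V$ be an adjoint varifold over $D$. If $0<s<r$ and $B_r(Y_0)\subset\subset D\times\R^m$, then
\begin{equation}\label{monoeq}
 \frac{\mu_V(B_r(Y_0))}{r^n}-\frac{\mu_V(B_s(Y_0))}{s^n}
 =\int_{(B_r(Y_0)\setminus B_s(Y_0))\times\Gr}\frac{\dist(Y-Y_0,T)^2}{|Y-Y_0|^{n+2}}\,dV.
\end{equation}
\end{lem}
\begin{proof}
The proof of \eqref{monoeq} for stationary varifolds (\cite[5.1]{Al}, \cite[\S\S17, 40]{Si1}) uses the identity $\int\diverge_TX\,dV=0$ only for fields $X=\gamma(|Y-Y_0|)(Y-Y_0)$, where $\gamma$ is a cut-off function which is constant near $0$. Such a field is the gradient of the compactly supported function $G(Y)=-\int_{|Y-Y_0|}^\infty t\gamma(t)\,dt$, and $\diverge_TX=\Delta_TG$. So \eqref{adjoint} suffices.
\end{proof}

Let $\omega_n$ be the volume of $B^n_1(0)$. As usual, it follows from \eqref{monoeq} that the \emph{density}
$$
 \Theta_V(Y):=\lim_{r\downarrow0}\frac{\mu_V(B_r(Y))}{\omega_nr^n}
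$$
exists everywhere and is locally bounded. Moreover, if varifolds $V_j$ satisfying \eqref{adjoint} converge weakly to $V$ and $Y_j\to Y$, then
\begin{equation}\label{usc}
 \limsup_j\Theta_{V_j}(Y_j)\leq\Theta_V(Y).
\end{equation}
In particular, $\Theta_V$ is upper semi-continuous.

\begin{lem}[Structure]\label{structure}
Let $V$ be an adjoint varifold over $D$. Then $d\mu_V=\Theta_V\,d\Hs^n$ on $\G_u$, and $T=T_Y\G_u$ for $V$-a.e. $(Y,T)$. In $D\setminus\Sigma$, the density is smooth and $\Delta_g\Theta_V=0$.
\end{lem}
\begin{proof}
By \eqref{monoeq}, $\mu_V(B_r(Y))\leq Cr^n$ locally uniformly. Thus $\mu_V$ vanishes on $\Hs^n$-null sets, and in particular over $\Sigma$. Take $G=\zeta|z-u(x)|^2$ in \eqref{adjoint}, where $0\leq\zeta\in C_c^\infty((D\setminus\Sigma)\times\R^m)$. On $\G_u$ we have
$$
 \Delta_TG=2\zeta\sum_\beta|P_T\nabla(z^\beta-u^\beta(x))|^2,
$$
with $P_T$ the orthogonal projection onto $T$. Hence $T=T_Y\G_u$ almost everywhere. Over $D\setminus\Sigma$ the graph is minimal, so $\Delta_{T_Y\G_u}G=\Delta_gG$ for every $G$. Now \eqref{adjoint} says that $\mu_V$ is a harmonic distribution on this smooth manifold. By Weyl's Lemma it is given there by a smooth harmonic function, which must be $\Theta_V$.
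\end{proof}

\subsection{Positivity of the Density}
The monotonicity formula gives no information at points of zero density. The next proposition excludes such points. We set
$$
 \Sigma_V^+:=\{x\in\Sigma\cap D:\Theta_V(x)>0\}.
$$
We will use that a compact set $S\subset\R^n$ with $\Hs^{n-2}(S)=0$ admits Lipschitz functions $0\leq\chi_j\leq1$, vanishing near $S$, such that
\begin{equation}\label{cutoff}
 \int_{\R^n}|1-\chi_j|^2+|D\chi_j|^2\,dx\to0.
\end{equation}
Indeed, cover $S$ by finitely many balls $B^n_{r_i}(x_i)$ with $\sum r_i^{n-2}<1/j$, and let $\chi_j$ be the minimum of $1$ and the functions $(|x-x_i|/r_i-1)^+$.

\begin{prop}[Positivity]\label{positive}
Let $V$ be a non-zero adjoint varifold over a connected open set $D$. If $\Hs^{n-2}(\Sigma_V^+)=0$, then $\Theta_V>0$ at every point of $D$. In particular, $\Sigma\cap D=\Sigma_V^+$.
\end{prop}
\begin{proof}
Write $\Theta:=\Theta_V$. All integrals below are taken over $\G_u$ with respect to $\Hs^n$. Given $\delta>0$, choose a smooth convex function $F$ with $F=0$ on $(-\infty,\delta]$ and $F'=1$ on $[2\delta,\infty)$, and set $v:=F(\Theta)$. Then $0\leq v\leq\Theta\leq v+2\delta$, and $\Delta_gv\geq0$ in $D\setminus\Sigma$.

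Fix $\zeta\in C_c^\infty(D)$. By upper semi-continuity,
$$
 S:=\Sigma\cap\{\Theta\geq\delta\}\cap\supp\zeta
$$
is a compact subset of $\Sigma_V^+$. Take $\chi_j$ as in \eqref{cutoff} and set $w:=\zeta\chi_jv$. The support of $w$ lies in $\{\Theta\geq\delta\}\cap\supp(\zeta\chi_j)$, which is a compact subset of $D\setminus\Sigma$. We may therefore integrate by parts on the smooth part of the graph. This gives
\begin{equation}\label{cacc}
 \int|\nabla_gw|^2=\int v^2|\nabla_g(\zeta\chi_j)|^2-\int\zeta^2\chi_j^2v\Delta_gv\leq\int\Theta^2|\nabla_g(\zeta\chi_j)|^2
\end{equation}
and, for $\varphi\in C_c^\infty(D)$,
\begin{equation}\label{parts}
 \int\nabla_gw\cdot\nabla_g\varphi=-\int w\,\Delta_{T_Y\G_u}(\varphi\circ\pi).
\end{equation}
The metric $g$ is uniformly comparable to the Euclidean one, and the right-hand side of \eqref{cacc} tends to $\int\Theta^2|\nabla_g\zeta|^2$ as $j\to\infty$. So if we let first $j\to\infty$ and then $\delta\to0$, the functions $w$ converge weakly in $W^{1,2}$ to $\zeta\Theta$. Hence $\Theta\in W^{1,2}_{\text{loc}}(D)$. Since $\Delta_{T_Y\G_u}(\varphi\circ\pi)$ is bounded, \eqref{parts} holds for $w=\zeta\Theta$.

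Choose $\zeta=1$ near $\supp\varphi$. By Lemma \ref{structure}, the right-hand side of \eqref{parts} becomes $-\int\Delta_T(\varphi\circ\pi)\,dV$. This vanishes by \eqref{adjoint}, as we may cut off $\varphi\circ\pi$ far from the graph. Thus $\Theta$ is a non-negative weak solution of the uniformly elliptic equation
$$
 \partial_i(\sqrt g\,g^{ij}\partial_j\Theta)=0\quad\text{in all of }D.
$$
It does not vanish almost everywhere, because $V\neq0$. By Moser's Harnack inequality \cite[Chapter 8]{GT}, its essential infimum on each ball compactly contained in $D$ is positive. Since $\Hs^n(\G_u\cap B_r(Y))\geq cr^n$ for $Y\in\G_u$ and $r$ small, the density is positive at every point.
\end{proof}

\section{Regularity of Lipschitz Viscosity Solutions}

\subsection{Dimension Reduction}
We continue to assume $n\geq3$. Our aim is to show that the hypothesis of Proposition \ref{positive} always holds. We do not yet know that blow-ups of $u$ are cones, so we work with the following substitute.

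\begin{defn}[Singular Pair]
A singular pair $(v,W)$ consists of a non-linear Lipschitz viscosity solution $v:\R^n\to\R^m$ with $v(0)=0$ and an adjoint varifold $W$ for $v$ over $\R^n$ such that $r^{-n}\mu_W(B_r(0))$ is a positive constant. Its spine is the subspace
$$
 L(W):=\{a\in\R^{n+m}:a\in T\text{ for $W$-a.e. }(Y,T)\}.
$$
\end{defn}

Let $V$ be an adjoint varifold for $u$, let $Y_0$ be a point of the graph over $\Sigma_V^+$, and let $r_j\to0$. Rescale $\G_u$ and $V$ by $Y\mapsto(Y-Y_0)/r_j$, multiplying the mass by $r_j^{-n}$. By the Arzel\`a--Ascoli Theorem and \eqref{monoeq}, a subsequence converges to a pair $(v,W)$ with $\mu_W(B_r(0))=\Theta_V(Y_0)\omega_nr^n$ for all $r$. By Theorem \ref{Savin}, $v$ is not linear. So $(v,W)$ is a singular pair, which we call a \emph{blow-up} of $(u,V)$ at $Y_0$.

\begin{lem}\label{spine}
Let $(v,W)$ be a singular pair.
\begin{enumerate}
 \item $Y\in T$ for $W$-a.e. $(Y,T)$.
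 \item If $\Theta_W(Y_0)\geq\Theta_W(0)$, then $Y_0\in L(W)$.
 \item If $(v',W')$ is a blow-up of $(v,W)$ at $Y_0$, then $L(W')\supset L(W)+\R Y_0$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is immediate from \eqref{monoeq}. In (2), the mass ratios centered at $Y_0$ increase from $\Theta_W(Y_0)$ at $r=0$ to $\Theta_W(0)$ at $r=\infty$, so they are constant. Then $Y-Y_0\in T$ almost everywhere by \eqref{monoeq}, and $Y_0\in T$ by (1). For (3), the rescaled varifolds are supported where $L(W)\subset T$ and $Y_0+r_jY\in T$. These conditions pass to the limit.
\end{proof}

\begin{lem}\label{codim3}
Every singular pair satisfies $\dim L(W)\leq n-3$.
\end{lem}
\begin{proof}
We first note that there is no $P\in\Gr$ with $T=P$ for $W$-a.e. $(Y,T)$. Otherwise, by Lemma \ref{spine}(1) and \eqref{adjoint}, $\mu_W$ would be a non-zero harmonic distribution on $P$. Its support would be all of $P$. Then $P\subset\G_v$, and $v$ would be linear. In particular, $\dim L(W)\leq n-1$.

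Choose a singular pair for which $L:=L(W)$ has the largest possible dimension $k$, and suppose $k\in\{n-2,n-1\}$. By maximality and Lemma \ref{spine}(3), $\Sigma_W^+\subset\pi(L)$. Since $L$ lies in a tangent plane of $\G_v$, the subspace $\pi(L)$ has dimension $k$. By Lemma \ref{structure}, $W$ has no mass over $\pi(L)$.

Let $D$ be a component of $\R^n\setminus\pi(L)$ over which $W\neq0$. Proposition \ref{positive} shows that $\Theta_W>0$ in $D$ and that $v$ is smooth in $D$. Hence, at every point $Y$ of the graph over $D$, the tangent plane contains both $L$ and $Y$. Differentiating the constant tangent fields $a\in L$ and the tangent field $Y$, we see that the second fundamental form $\mathrm{II}$ satisfies $\mathrm{II}(a,\cdot)=0$ for all $a\in L+\R Y$. This space has dimension $k+1\geq n-1$. As $\mathrm{II}$ is trace-free, it vanishes. So the graph over $D$ lies in a plane $P\in\Gr$ containing $L$.

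By the first paragraph, there must be more than one such component. Thus $k=n-1$ and $\G_v$ is the union of two half-planes $L+[0,\infty)e_i$, where $e_1,e_2\perp L$ are unit vectors. Since $v$ is not linear, $1+e_1\cdot e_2>0$. Therefore
$$
 G(Y):=\dist(Y,L)^2-(e_1+e_2)\cdot Y
$$
has a local maximum on $\G_v$ at the origin. But $\Delta_TG\geq2$ for all $T\in\Gr$, which contradicts Definition \ref{viscdef}.
\end{proof}

\begin{prop}\label{strat}
For every adjoint varifold $V$, the set $\Sigma_V^+$ has Hausdorff dimension at most $n-3$.
\end{prop}
\begin{proof}
We regard $\Sigma_V^+$ as a subset of the graph. Fix $s>n-3$. The part of $\overline B_1(0)$ within distance $\epsilon$ of an $(n-3)$-plane can be covered by $N\leq C\epsilon^{3-n}$ sets of diameter at most $\epsilon$. Choose $\epsilon\in(0,1)$ so that $N\epsilon^s\leq\frac12$.

For each $Y\in\Sigma_V^+$ there is an $i\in\mathbb{N}$ such that, for all $r\leq1/i$, the set
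$$
 \{Y'\in\overline B_r(Y):\Theta_V(Y')\geq\Theta_V(Y)-1/i\}
$$
lies within distance $\epsilon r$ of an $(n-3)$-plane through $Y$. Indeed, suppose this fails for each $i$ at some radius $r_i\leq1/i$. Let $(v,W)$ be a blow-up along a subsequence of the $r_i$. By Lemma \ref{codim3}, $L(W)$ lies in an $(n-3)$-dimensional subspace $L'$. Using \eqref{usc}, we obtain a point $Y_0$ with $\dist(Y_0,L')\geq\epsilon$ and $\Theta_W(Y_0)\geq\Theta_W(0)$. This contradicts Lemma \ref{spine}(2).

Let $E_{i,l}$ consist of those $Y\in\Sigma_V^+$ for which the index $i$ works and $l<i\Theta_V(Y)\leq l+1$. These countably many sets cover $\Sigma_V^+$. Any subset of $E_{i,l}$ of diameter at most $r\leq1/i$ is a union of $N$ subsets of diameter at most $\epsilon r$. Iterating gives $\Hs^s(E_{i,l})=0$.
\end{proof}

\subsection{Stationarity and Partial Regularity}
We now have everything needed for the main theorem.

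\begin{thm}[Stationarity of Lipschitz Viscosity Solutions]\label{main}
Let $n,m\geq1$. A locally Lipschitz map $u:\Omega\subset\R^n\to\R^m$ is a viscosity solution to the minimal surface system if and only if it is stationary. In this case $u$ is real analytic if $n\leq3$, and is real analytic away from a closed set of Hausdorff dimension at most $n-4$ if $n\geq4$.
\end{thm}
\begin{proof}
By Theorem \ref{known}, we only need to show that a Lipschitz viscosity solution is stationary. Suppose first that $n\geq3$, and let $B=B_r^n(x_0)\subset\subset\Omega$. Lemma \ref{exist} gives a non-zero adjoint varifold $V$ over the connected set $D:=B\setminus\{x_0\}$. By Propositions \ref{strat} and \ref{positive}, $\Sigma\cap D=\Sigma_V^+$, and this set has dimension at most $n-3$. It follows that $\Hs^{n-2}(\Sigma)=0$.

Given $X\in C_c^1(\Omega\times\R^m;\R^{n+m})$, take $\chi_j$ as in \eqref{cutoff} for $S=\Sigma\cap\pi(\supp X)$. The smooth part of the graph is minimal, so $\int_{\G_u}\diverge_{\G_u}(\chi_jX)\,d\Hs^n=0$. Letting $j\to\infty$ shows that $u$ is stationary.

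If $n\leq2$, we add variables as in Remark \ref{dummy}. The case $n=3$ then shows that $u$ is smooth, hence stationary.
\end{proof}

The dimension bound can be made quantitative. For $u$ defined on $B_1^n(0)$ and $x\in B^n_{1/2}(0)$, let $r_u(x)$ be the supremum of all $r\leq\frac14$ such that $u\in C^2(B^n_r(x))$ and $|D^2u|\leq1/r$ there. We set $r_u=0$ on $\Sigma$.

We recall the result of \cite{NV} that we need. A ball centered on a stationary integral $n$-varifold is called \emph{$(k,\epsilon)$-symmetric} if, after rescaling it to the unit ball, the varifold is $\epsilon$-close there, in a fixed metric for weak convergence, to a cone invariant under translations in a $k$-dimensional subspace. Let $S^k_{\epsilon,r}$ be the set of points $Y$ of the support for which no $B_s(Y)$ with $r\leq s<1$ is $(k+1,\epsilon)$-symmetric. Theorems 1.3 and 1.4 in \cite{NV} state that, in $B_1\subset\R^{n+m}$, the $r$-neighborhood of $S^k_{\epsilon,r}$ has volume at most $Cr^{n+m-k}$, and that $\bigcap_rS^k_{\epsilon,r}$ is $k$-rectifiable with $\Hs^k$-measure at most $C$. Here $C$ depends only on $n+m$, $\epsilon$ and a bound for the mass in $B_2$.

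\begin{thm}[Optimal Partial Regularity]\label{partreg}
Let $n\geq4$ and let $u:B_1^n(0)\to\R^m$ be a viscosity solution with $\Lip u\leq M$. Then $\Sigma$ is countably $(n-4)$-rectifiable, and there is a $C=C(n,m,M)$ such that
$$
 \Hs^{n-4}(\Sigma\cap B^n_{1/2}(0))\leq C\quad\text{and}\quad|\{x\in B^n_{1/2}(0):r_u(x)<r\}|\leq Cr^4\ \text{ for all }r>0.
$$
In particular, $D^2u$ is bounded in weak $L^4(B^n_{1/2}(0))$.
\end{thm}
\begin{proof}
We claim that there are $\epsilon,c>0$, depending only on $n$, $m$ and $M$, such that $r_u(x)\geq cs$ whenever $s\leq\frac14$ and $B_s((x,u(x)))$ is $(n-3,\epsilon)$-symmetric. If not, rescaling gives solutions $u_j$ on $B^n_2(0)$ with $u_j(0)=0$ and $r_{u_j}(0)\to0$, for which $B_1(0)$ is $(n-3,1/j)$-symmetric. A subsequence converges uniformly to a Lipschitz viscosity solution $v$. By Theorem \ref{Savin}, $v$ is singular at $0$. The graphs satisfy uniform upper and lower area bounds in balls, so $\G_v$ is the support of a varifold limit. Hence, in $B_1(0)$, it is invariant under translations in an $(n-3)$-dimensional subspace. The singular set of $v$ then has dimension at least $n-3$, contrary to Theorem \ref{main}.

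By Theorem \ref{main}, $\G_u$ is a stationary integral varifold, with mass controlled by $M$. After a fixed rescaling and covering, we may apply the results of \cite{NV} with $k=n-4$. By the claim, the graph over $\{r_u<cr\}$ lies in $S^{n-4}_{\epsilon,r}$. Its $r$-neighborhood has volume at least $\omega_mr^m|\{r_u<cr\}|$ and at most $Cr^{m+4}$. This proves the second estimate. The statements about $\Sigma$ follow because the graph over $\Sigma$ lies in $\bigcap_rS^{n-4}_{\epsilon,r}$.
\end{proof}

\begin{rmk}
Extend \eqref{LOcone} trivially to $\R^4\times\R^{n-4}$. Its singular set is an $(n-4)$-plane and its Hessian is not locally in $L^4$. So the exponents in Theorems \ref{main} and \ref{partreg} are optimal for all $n\geq4$ and $m\geq3$.
\end{rmk}

\section{Continuous Viscosity Solutions}

Definition \ref{viscdef} and Theorem \ref{Savin} require only continuity, so one might hope that some form of Theorem \ref{main} holds in that generality. We show that even regularity at a single point can fail.

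\begin{thm}[Nowhere Differentiable Solutions]\label{wild}
If $n\geq8$ and $m\geq10$, there is a continuous viscosity solution $u:B_1^n(0)\to\R^m$ to the minimal surface system which is nowhere differentiable. No non-empty open piece of $\G_u$ is the support of a stationary integral $n$-varifold.
\end{thm}

The main step is to build a graph over $\R^3$ which, as far as barriers can tell, is a nine-dimensional surface of bounded mean curvature.

\begin{prop}\label{rough}
There is a continuous map $f:\R^3\to\R^{10}$ with the following property. If $G\in C^2(\R^{13})$ and $G|_{\G_f}$ has a local maximum at $Y$, then there is a nine-dimensional subspace $L\subset\{0\}\times\R^{10}$ such that
\begin{equation}\label{nine}
 L\perp\nabla G(Y)\quad\text{and}\quad\Delta_LG(Y)\leq12|\nabla G(Y)|.
\end{equation}
\end{prop}

We will obtain $\G_f$ as a decreasing intersection of closed domains with the same property. We then cancel the mean curvature by translating $\G_f$ along a saddle surface.

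\subsection{A Shadowing Lemma}
Let $\T:=\R^3/\mathbb{Z}^3$, with the distance $d$ induced by the $\ell^1$ norm. By a \emph{path} we always mean a $1$-Lipschitz curve in $(\T,d)$. The next lemma says that three variables can imitate any number of additional ones, at no cost in speed.

\begin{lem}[Shadowing]\label{shadow}
Let $k\geq1$, let $\epsilon>0$ and let $\omega$ be a modulus of continuity. There is a continuous map $S:\T\to[0,1]^k$ with the following property. If $\gamma:[0,1]\to\T$ is a path and $a:[0,1]\to[0,1]^k$ has modulus $\omega$ and satisfies $a(0)=S(\gamma(0))$, then there is a path $\tilde\gamma$ with $\tilde\gamma(0)=\gamma(0)$ and
$$
 d(\tilde\gamma(t),\gamma(t))+|S(\tilde\gamma(t))-a(t)|\leq\epsilon\quad\text{for all }t\in[0,1].
$$
\end{lem}
\begin{proof}
Suppose $k=1$. For a large integer $j$, set $\theta(t):=2\dist(jt,\mathbb{Z})$ and let $S(y)$ be the median of $\theta(y^1)$, $\theta(y^2)$ and $\theta(y^3)$. Given $y,y'\in\T$ and $a'\in[0,1]$, we start at $y$ and make three moves.
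\begin{itemize}
 \item[(i)] Move two coordinates so that their $\theta$-values go monotonically to the median.
 \item[(ii)] Move all three coordinates so that their common $\theta$-value goes monotonically to $a'$.
 \item[(iii)] Move each coordinate in turn, by a multiple of $1/j$, to within $1/j$ of the corresponding coordinate of $y'$.
\end{itemize}
The median is constant during (i) and (iii). The resulting curve has length at most $d(y,y')+C/j$ and ends within $3/j$ of $y'$. Along it, $S$ goes monotonically from $S(y)$ to $a'$.

Concatenate such curves with the successive targets $(y',a')=(\gamma(i/l),a(i/l))$, $i=1,\ldots,l$. Each has length at most $1/l+C/j$, and we traverse it in exactly that time. Restricting to $[0,1]$ gives the required path if first $l$ and then $j$ are chosen large, depending only on $\omega$ and $\epsilon$.

For $k>1$, choose the first $k-1$ components of $S$ by induction, with accuracy $\epsilon/2$. Then apply the case $k=1$ to the resulting path and the last component of $a$. Use an accuracy $\epsilon'\leq\epsilon/4$ so small that the first $k-1$ components vary by at most $\epsilon/4$ over distances $\epsilon'$.
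\end{proof}

\subsection{Shrinking the Fibers}
Points of $\T\times\R^{10}$ are written $(y,w)$. A \emph{jet} is a polynomial
$$
 J(t,v)=qt+p\cdot v+\tfrac12Xv\cdot v,\qquad t\in\R,\ v\in\R^{10},
$$
with $X$ symmetric. Given $h>0$, $\eta\in(0,\frac1{100})$ and a non-zero $N\in\R^{10}$, we say that $J$ has \emph{type $(h,\eta,N)$} if
$$
 |p-N|\leq\eta|N|\quad\text{and}\quad q+\tr_{p^\perp}X\leq h|p|.
$$

\begin{defn}[Admissible Function]\label{admissible}
Let $\phi:\T\times\R^{10}\to\R$ be locally Lipschitz, with $\phi\to+\infty$ uniformly as $|w|\to\infty$. We call $\phi$ $(h,\eta)$-admissible if there are $\sigma,\tau>0$, a continuous map $b:\T\to\R^{10}$ and a field $N\in C_c^\infty(\T\times\R^{10};\R^{10})$ such that the following hold, with $\mathcal B:=\{|\phi|\leq\sigma\}$.
\begin{itemize}
 \item[(a)] $\phi(y,b(y))<-\sigma$ for all $y$, and $N\cdot(w-b(y))>\frac1{10}|N||w-b(y)|$ on $\mathcal B$.
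 \item[(b)] For each $(y,w)\in\mathcal B$ there are a path $\gamma$ with $\gamma(0)=y$ and a jet $J$ of type $(h,\eta,N(y,w))$ such that
 $$
  \phi(\gamma(t),w+v)\leq\phi(y,w)+J(t,v)\quad\text{for }0\leq t\leq\tau,\ |v|\leq\tau.
 $$
 The coefficients of $J$ are bounded independently of $(y,w)$.
\end{itemize}
\end{defn}

Condition (b) will give \eqref{nine} for the set $\{\phi\leq0\}$, while condition (a) keeps the fibers of this set non-empty and star-shaped. Note that $|N|$ is bounded below on the compact set $\mathcal B$. Taking $t=0$ in (b) shows that, for every $y$,
\begin{equation}\label{grad}
 |\nabla_w\phi-N|\leq\eta|N|\quad\text{for a.e. $w$ with }(y,w)\in\mathcal B.
\end{equation}

\begin{lem}[Inductive Step]\label{step}
Let $\phi$ be $(h,\eta)$-admissible, and let $h'>h$ and $\eta<\eta'<\frac1{100}$. For every sufficiently small $\delta>0$ there are an $(h',\eta')$-admissible function $\phi'$ and a continuous map $b':\T\to\R^{10}$ such that
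$$
 \phi'(y,w)\geq\max\{\phi(y,w),\,|w-b'(y)|-\delta\}.
$$
\end{lem}
\begin{proof}
Set $\kappa:=\delta^2$. We intersect each fiber with a ball of radius $\delta$. We first treat the center of the ball as an independent variable, and then eliminate it using Lemma \ref{shadow}.

\smallskip\noindent
\emph{Step 1: The set of centers.} Put
$$
 \tilde\phi:=\phi+\tfrac\delta5|N|\quad\text{and}\quad Z:=\{\tilde\phi\leq0\}.
$$
For $\delta$ small, $\phi\leq-3\kappa$ on $Z$, $\tilde\phi(y,b(y))<0$, and the zeros of $\tilde\phi$ lie in $\{|\phi|\leq\sigma/2\}$. By (a) and \eqref{grad}, the restriction of $\tilde\phi(y,\cdot)$ to a ray from $b(y)$ is strictly increasing near each of its zeros. So it has exactly one zero, which depends continuously on $y$ and on the ray. Hence there is a homeomorphism $Z\to\T\times[0,1]^{10}$ which preserves $y$.

Suppose that $(y,c)\in Z$, $|w-c|\leq\delta+\kappa$ and $\phi(y,w)\leq\kappa$. Write $N_0:=N(y,w)$. We claim that the following hold for $\delta$ small.
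\begin{itemize}
 \item[(A)] If $\phi(y,w)\geq-4\kappa$, then $|w-c|\geq\delta/6$ and $N_0\cdot(w-c)\geq\frac16|N_0||w-c|$.
 \item[(B)] There is a $c_1$ with $|c_1-w|\leq\delta/2$ and $\tilde\phi(y,c+s(c_1-c))\leq-\kappa s$ for all $s\in[0,1]$.
\end{itemize}
If $\phi(y,w)<-\sigma/2$, then (A) is vacuous and (B) holds with $c_1=w$. Otherwise, \eqref{grad} shows that
\begin{equation}\label{almostlin}
 w'\mapsto\tilde\phi(y,w')-N_0\cdot w'\ \text{ is $\tfrac1{50}|N_0|$-Lipschitz on }B_{3\delta}(w).
\end{equation}
In the situation of (A) we have $\tilde\phi(y,w)-\tilde\phi(y,c)\geq\frac\delta5|N_0|-4\kappa$. Therefore
$$
 N_0\cdot(w-c)\geq\tfrac\delta5|N_0|-4\kappa-\tfrac1{50}(\delta+\kappa)|N_0|\geq\tfrac16(\delta+\kappa)|N_0|,
$$
which proves (A). For (B), take $c_1:=w-\frac\delta2N_0/|N_0|$. By \eqref{almostlin}, $\tilde\phi(y,c_1)\leq-\frac\delta4|N_0|$. Using \eqref{almostlin} again, with $|c_1-c|\leq2\delta$, we get
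$$
 \tilde\phi(y,c+s(c_1-c))\leq(1-s)\tilde\phi(y,c)+s\tilde\phi(y,c_1)+\tfrac{4}{50}s(1-s)\delta|N_0|\leq-\kappa s.
$$
From now on $\delta$ is fixed.

\smallskip\noindent
\emph{Step 2: Moving the center freely.} Let $\chi$ be a smooth convex function with $\chi(t)=\max\{t,0\}$ for $|t|\geq\kappa$. With $\rho:=|w-c|-\delta$, define
$$
 \Phi(y,c,w):=\phi+\chi(\rho-\phi),\qquad\mathcal K:=\{(y,c,w):(y,c)\in Z,\ |\Phi|\leq\kappa\}.
$$
The expression for $\Phi$ is non-decreasing in $\phi$, and
$$
 \max\{\phi,\rho\}\leq\Phi\leq\max\{\phi,\rho\}+\kappa.
$$
So $-2\kappa\leq\max\{\phi,\rho\}\leq\kappa$ on the compact set $\mathcal K$. At a point of $\mathcal K$ with $\rho-\phi\leq2\kappa$, we have $\phi\geq-4\kappa$ and (A) applies. At a point with $\rho-\phi\geq-2\kappa$, we have $|w-c|\geq\delta-4\kappa$. Thus $|w-c|\geq\delta/6$ on $\mathcal K$, and the functions
$$
 \lambda:=\chi'(\rho-\phi)\in[0,1],\qquad e:=\frac{w-c}{|w-c|},\qquad\widehat N:=(1-\lambda)N+\lambda e
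$$
are continuous on $\mathcal K$. Since (A) applies wherever $\lambda<1$,
\begin{equation}\label{Nhat}
 \widehat N\cdot e\geq\tfrac16|\widehat N|>0\quad\text{and}\quad|\widehat N|\geq(1-\lambda)|N|.
\end{equation}

Fix $h<h_1<h_2<h'$. We claim that there are $\Lambda,\beta>0$ and $\tau_1\in(0,1)$ with the following property. For each $\alpha=(y,c,w)\in\mathcal K$ there are a path $\gamma_\alpha$ starting at $y$, a $\Lambda$-Lipschitz curve $c_\alpha$ starting at $c$, and a jet $J_\alpha$ of type $(h_2,\eta,\widehat N(\alpha))$, bounded independently of $\alpha$, such that $(\gamma_\alpha(t),c_\alpha(t))\in Z$ and
\begin{equation}\label{free}
 \Phi(\gamma_\alpha(t),c_\alpha(t),w+v)+\beta(t+|v|^2)\leq\Phi(\alpha)+J_\alpha(t,v)
\end{equation}
for $0\leq t\leq\tau_1$ and $|v|\leq\tau_1$.

To see this, take $c_1$ from (B) and set $c_\alpha(t):=c+\Lambda t(c_1-c)$. If $\rho-\phi\leq2\kappa$ at $\alpha$, take $\gamma_\alpha$ and $J$ from (b). Otherwise $\Phi=\rho$ in a neighborhood of $\alpha$ of uniform size, and we take $\gamma_\alpha$ constant and $J=0$. If $\Lambda$ is large, then
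$$
 \tilde\phi(\gamma_\alpha(t),c_\alpha(t))\leq-\kappa\Lambda t+Ct\leq0\quad\text{for small }t\geq0,
$$
so the curve stays in $Z$. We bound $\Phi(\gamma_\alpha(t),c_\alpha(t),w+v)$ from above by substituting $\phi(y,w)+J(t,v)$ for $\phi$. The result is smooth near $(t,v)=(0,0)$ and equals
$$
 \Phi(\alpha)+\hat qt+\hat p\cdot v+\tfrac12\widehat Xv\cdot v+O(t^2+t|v|+|v|^3),
$$
uniformly in $\alpha$. In terms of the coefficients $q,p,X$ of $J$,
\begin{gather*}
 \hat p=(1-\lambda)p+\lambda e,\qquad\hat q=(1-\lambda)q-\lambda\Lambda\,e\cdot(c_1-c),\\
 \widehat X=(1-\lambda)X+\lambda\frac{I-e\otimes e}{|w-c|}+\chi''(\rho-\phi)\,(e-p)\otimes(e-p).
\end{gather*}
By \eqref{Nhat}, $|\hat p-\widehat N|\leq\eta|\widehat N|$. In particular $|\hat p|$ is bounded below. If $\lambda>0$, then $e\cdot(c_1-c)\geq|w-c|-\delta/2\geq\delta/3$, so the term containing $\Lambda$ is never positive. Note also that $\chi''\to0$ as $\chi'\to0$. Hence there is a $\lambda_0>0$, independent of $\Lambda$, such that
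$$
 \hat q+\tr_{\hat p^\perp}\widehat X\leq h_1|\hat p|
$$
whenever $\lambda\leq\lambda_0$. By taking $\Lambda$ large, we obtain the same inequality when $\lambda\geq\lambda_0$. The claim follows with
$$
 J_\alpha(t,v):=\hat qt+\hat p\cdot v+\tfrac12\widehat Xv\cdot v+2\beta(t+|v|^2)
$$
if we choose first $\beta$ and then $\tau_1$ small.

\smallskip\noindent
\emph{Step 3: Eliminating the center.} Let $\epsilon>0$. The curves $(\gamma_\alpha,c_\alpha)$, extended to be constant after time $\tau_1$, remain equicontinuous under the homeomorphism $Z\to\T\times[0,1]^{10}$. So Lemma \ref{shadow} gives a continuous map $b':\T\to\R^{10}$, with graph in $Z$, having the following property. For each $\alpha\in\mathcal K$ of the form $(y_\alpha,b'(y_\alpha),w_\alpha)$ there is a path $\tilde\gamma_\alpha$ starting at $y_\alpha$ such that
\begin{equation}\label{close}
 d(\tilde\gamma_\alpha,\gamma_\alpha)+|b'(\tilde\gamma_\alpha)-c_\alpha|\leq\epsilon\quad\text{on }[0,\tau_1].
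\end{equation}
Let $\mathcal F$ be the closure of the family of all these tuples $(\alpha,J_\alpha,\gamma_\alpha,c_\alpha,\tilde\gamma_\alpha)$. It is compact by the Arzel\`a--Ascoli Theorem. Its members still have all the properties listed in Step 2 and in \eqref{close}, and we keep the same notation for them.

Set $\Psi(y,w):=\Phi(y,b'(y),w)$. Let $C_0$ be a Lipschitz constant for $\Phi$ on a large bounded set; it does not depend on $\epsilon$. Choose $A\geq1$ so that $|b'(y)-b'(y')|\leq\epsilon+A\,d(y,y')$ for all $y,y'$. On $\{|\Psi|\leq\kappa\}$, define
$$
 \psi(y,w):=\min\Big\{\Phi(\alpha)+J_\alpha(t,v)+(2C_0+1)A\,d(y,\tilde\gamma_\alpha(t))\Big\},\qquad v:=w-w_\alpha.
$$
The minimum is taken over $t\in[0,\tau_1]$ and over the members of $\mathcal F$ with $|v|\leq\tau_1$. The choice $\alpha=(y,b'(y),w)$, $t=0$ shows that $\psi\leq\Psi$. By \eqref{free} and \eqref{close}, the expression in braces is always at least
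$$
 \Psi(y,w)-2C_0\epsilon+\beta(t+|v|^2)+A\,d(y,\tilde\gamma_\alpha(t)).
$$
Hence $\Psi-2C_0\epsilon\leq\psi\leq\Psi$, and every minimizer satisfies
$$
 \beta(t+|v|^2)+A\,d(y,\tilde\gamma_\alpha(t))\leq2C_0\epsilon.
$$
Together with \eqref{close}, this shows that $t$, $|v|$ and the distance from $\alpha$ to $(y,b'(y),w)$ are all $O(\sqrt\epsilon)$, with constants independent of $\epsilon$.

Take $\epsilon$ so small that $t,|v|\leq\tau_1/2$ for all minimizers. A minimizer at one point is then a competitor at all nearby points, so $\psi$ is locally Lipschitz. Moreover, the path $\gamma(s):=y+\tilde\gamma_\alpha(t+s)-\tilde\gamma_\alpha(t)$ starts at $y$, and
\begin{equation}\label{newjet}
 \psi(\gamma(s),w+v')\leq\psi(y,w)+J_\alpha(t+s,v+v')-J_\alpha(t,v)
\end{equation}
for $0\leq s\leq\tau_1/2$ and $|v'|\leq\tau_1/2$, whenever the left-hand side is defined. The difference on the right is a jet in $(s,v')$ whose coefficients differ from those of $J_\alpha$ by $O(\sqrt\epsilon)$. Fix $\eta_1\in(\eta,\eta')$. As $\widehat N$ is continuous and non-vanishing on $\mathcal K$, this jet has type $(h',\eta_1,\widehat N(y,b'(y),w))$ once $\epsilon$ is small.

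It remains to extend $\psi$. We may assume $2C_0\epsilon\leq\kappa/8$. Choose a smooth function $\Psi_1$ with $\Psi-2C_0\epsilon\leq\Psi_1\leq\Psi$. Choose a smooth cut-off $0\leq\zeta\leq1$ which equals $1$ on $\{|\Psi|\leq\kappa/2\}$ and is supported in $\{|\Psi|<\kappa\}$. Set
$$
 \phi':=\zeta\psi+(1-\zeta)\Psi_1+2C_0\epsilon,\qquad\sigma':=\kappa/4.
$$
Then $\phi'$ is locally Lipschitz and $\Psi\leq\phi'\leq\Psi+\kappa/8$, which gives the inequality in the statement. The set $\mathcal B':=\{|\phi'|\leq\sigma'\}$ is a compact subset of $\{|\Psi|<\kappa/2\}$. Let $N'$ be a smooth, compactly supported field which is sufficiently close to $\widehat N(y,b'(y),w)$ on $\mathcal B'$. Since $\Psi(y,b'(y))\leq-2\kappa$, condition (a) for $\phi'$ follows from \eqref{Nhat}. Condition (b), with a small $\tau'>0$, follows from \eqref{newjet}.
\end{proof}

\subsection{Construction of the Solution}

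\begin{proof}[Proof of Proposition \ref{rough}]
The function $\phi_0:=|w|-1$ is $(10,\frac1{200})$-admissible. Indeed, take $\sigma=\frac1{10}$, $b=0$, $N=w/|w|$ on $\mathcal B$ and constant paths, and use
$$
 |w+v|\leq|w|+\frac{w\cdot v}{|w|}+\frac{|v|^2}{2|w|}.
$$
Applying Lemma \ref{step} repeatedly, we obtain an increasing sequence of $(h_j,\eta_j)$-admissible functions $\phi_j$, with $h_j<11$ and $\eta_j<\frac1{100}$, such that the fibers of the compact sets $Z_j:=\{\phi_j\leq0\}$ over $\T$ are non-empty and have diameter at most $1/j$. Thus $\bigcap_jZ_j$ is the graph of a map $f$. It is continuous because its graph is compact. We lift $f$ and the $Z_j$ periodically to $\R^3$.

Suppose $G|_{Z_j}$ has a local maximum at $(y,w)$. If $\phi_j(y,w)<0$, then $\nabla G=0$ and $D^2G\leq0$ there, so \eqref{nine} holds. Otherwise, take $\gamma$ and $J$ from (b). For small $t\geq0$ and $v$, the point $(\gamma(t),w+v)$ lies in $Z_j$ whenever $J(t,v)\leq0$. Setting $t=0$, the first and second order conditions for a constrained maximum give a $\mu\geq0$ with
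$$
 \nabla_wG=\mu p\quad\text{and}\quad D_w^2G\leq\mu X\ \text{ on }p^\perp.
$$
Next take $v=-tq'p/|p|^2$ with $q'>q$, so that $J(t,v)\leq0$ for small $t$. Letting $t\downarrow0$ and then $q'\downarrow q$, we find $-\mu q\leq|\nabla_yG|$. With $L:=\{0\}\times p^\perp$, it follows that
$$
 \Delta_LG\leq\mu(11|p|-q)\leq11|\nabla_wG|+|\nabla_yG|\leq12|\nabla G|.
$$

Finally, suppose $G|_{\G_f}$ has a local maximum at $Y$. After subtracting $|\cdot-Y|^4$, we may assume that it is strict. Then $G|_{Z_j}$ has local maxima at points converging to $Y$, and \eqref{nine} passes to the limit along a subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wild}]
By Remark \ref{dummy}, it is enough to construct $u$ when $n=8$ and $m=10$. The trace-free quadratic forms on $\R^5$ make up a space of dimension $14$. Let
$$
 Q=(Q',Q''):\R^5\to\R^3\times\R^{10}
$$
have thirteen linearly independent such forms as its components. A non-zero trace-free form takes a positive value. So, after multiplying $Q$ by a large constant, for each $\nu\in\R^{13}$ there is a unit vector $a\in\R^5$ with
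\begin{equation}\label{saddle}
 \nu\cdot Q(a)\geq84|\nu|.
\end{equation}
Choose $r_0>0$ so that $|DQ|\leq1$ on $B^5_{r_0}(0)$, and define
$$
 u(\xi,x'):=Q''(\xi)+f(x'-Q'(\xi))\quad\text{for }(\xi,x')\in B^5_{r_0}(0)\times\R^3.
$$
Its graph is $\{(\xi,Y+Q(\xi)):|\xi|<r_0,\ Y\in\G_f\}$.

Suppose $G|_{\G_u}$ has a local maximum at $(\xi,Y+Q(\xi))$. At this point, let $\nu$ be the gradient of $G$ in the last thirteen variables, and let $\mu_1\leq\mu_2\leq\cdots$ be the eigenvalues of $D^2G$ restricted to $(\nabla G)^\perp$. Freezing $\xi$ and applying Proposition \ref{rough} gives
\begin{equation}\label{sum9}
 \mu_1+\cdots+\mu_9\leq12|\nu|.
\end{equation}
Now take $a$ as in \eqref{saddle}. The curve $t\mapsto(\xi+ta,Y+Q(\xi+ta))$ lies in $\G_u$. Its initial velocity $e$ therefore satisfies $e\perp\nabla G$ and
$$
 D^2G(e,e)+2\nu\cdot Q(a)\leq0.
$$
Since $1\leq|e|^2\leq2$, we get $\mu_1\leq-84|\nu|$. If $\mu_1+\cdots+\mu_8$ were positive, we would have $7\mu_9\geq\mu_2+\cdots+\mu_8>84|\nu|$, and so $\mu_1+\cdots+\mu_9>\mu_9>12|\nu|$. This contradicts \eqref{sum9}. Hence $\mu_1+\cdots+\mu_8\leq0$, and $u$ is a viscosity solution.

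To see that $u$ is nowhere differentiable, it suffices to show that for every $y_0\in\R^3$ and all small $r$,
$$
 \max_{|y-y_0|=r}|f(y)-f(y_0)|^2\geq\frac r2.
$$
If this fails, then $G(y,w):=|w-f(y_0)|^2-|y-y_0|^2/(2r)$ has a local maximum on $\G_f$ over some $y\in B_r^3(y_0)$. There \eqref{nine} gives
$$
 18\leq12\big(1+2|f(y)-f(y_0)|\big),
$$
which is false for small $r$. A rescaling places $u$ on the unit ball.

Lastly, for any $n\geq8$ and $m\geq10$, suppose that an open piece of $\G_u$ is the support of a stationary integral $n$-varifold. By Allard's Theorem \cite[\S8]{Al}, a smaller piece is a smooth $n$-dimensional submanifold. Its image under $\pi$ is open. By Sard's Theorem, $\pi$ restricts to a local diffeomorphism near one of its points. Then $u$ is smooth on an open set, a contradiction.
\end{proof}

We have not tried to minimize the dimensions in Theorem \ref{wild}, and our methods do not decide what happens between the continuous and the Lipschitz classes.

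\begin{ques}
Are continuous viscosity solutions stationary when $n=2$? In general dimensions, are they stationary if the graph has locally finite $\Hs^n$-measure?
\end{ques}

\end{document}
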